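\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\Ex{\mathsf E}
\newcommand\Prb{\mathsf{Pr}}
\newcommand\wt{\mathsf{wt}}
\newcommand\PP{\mathcal P}
\newcommand\ol{\overline}
\numberwithin{equation}{section}
\newtheoremstyle{numfirst}{9pt}{9pt}{\itshape}{0pt}{\bfseries}{.}{ }
{\thmnumber{(#2)}\thmname{ #1}}
\theoremstyle{numfirst}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{pro}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\begin{document}
\title[Self-avoiding walks on lamplighter groups]
{The Brownian limit and the displacement exponent for self-avoiding walks
on lamplighter groups and related groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that self-avoiding walk is diffusive on every Cayley graph of a
lamplighter group $F\wr\Z$ with finite $F$, of a solvable Baumslag-Solitar group
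$BS(1,q)$, and of a lattice in $\mathsf{Sol}$. On every Cayley graph of
$\Z\wr\Z$, its displacement exponent is $3/4$. More generally, consider any
Cayley graph of a metabelian group of exponential growth, or of a group whose
commutator subgroup is not finitely generated. We show that the image of the
walk in any free abelian quotient converges to a non-degenerate Brownian motion,
that the infinite self-avoiding walk exists, and that the number of $n$-step
walks is asymptotic to a constant times $\mu^n$. The proofs use neither the lace
expansion nor a small parameter.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

A lamplighter walks along $\Z$ and switches some of the lamps that he passes.
His state consists of his position and the finite set of lamps that are lit, and
these states form the wreath product $\Z_2\wr\Z$. We impose one rule. He may
return to a place as often as he likes, but never with the lamps exactly as they
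were at an earlier visit to that place. If all permitted histories with $n$
steps are equally likely, we obtain \emph{self-avoiding walk} (SAW) on the
lamplighter group. How far does a typical history lead? The Cayley graph is full
of trees, on which SAW has positive speed. On the other hand, it is amenable,
and simple random walk covers only a distance of order $\sqrt n$. We shall see
that SAW also covers a distance of order $\sqrt n$, for every choice of the
lamplighter's moves.

Let us formulate the problem in general. Let $\Gamma$ be an infinite group with
unit element $o$ and a finite symmetric generating set $S\not\ni o$, and let
$d$ be the distance in the Cayley graph. Write $c_n$ for the number of $n$-step
paths from $o$ that visit no vertex twice. By submultiplicativity, the
\emph{connective constant} $\mu=\lim_n c_n^{1/n}$ exists, and $c_n\ge\mu^n$.
Let $W=\bigl(W(0),\dots,W(n)\bigr)$ be uniformly distributed among those paths,
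with expectation $\Ex_n$. The two basic problems (Questions 1.1 and 1.2 in
{\sc Hutchcroft} \cite{Hut}) are to find the asymptotic behaviour of $c_n$ and of
the distance $d(o,W(n))$. If
$$
\Ex_n\, d\bigl(o,W(n)\bigr)=n^{\nu+o(1)},
$$
then $\nu$ is called the \emph{displacement exponent.} One expects that it does
not depend on $S$. For background, see the book by {\sc Madras and Slade}
\cite{MaSl} and the survey by {\sc Grimmett and Li} \cite{GrLi2}.

On Euclidean lattices, we mention {\sc Brydges and Spencer} \cite{BrSp},
{\sc Lawler} \cite{Law}, {\sc Hara and Slade} \cite{HaSl} (lace expansion,
infinite SAW and Brownian limit in high dimensions), {\sc Duminil-Copin and
Hammond} \cite{DCH} (sub-ballisticity), and the recent preprint \cite{OAI}
(diameter exponent $3/4$ on the honeycomb lattice). The lace expansion needs a
small parameter, which is why its results concern particular generating sets.
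On other transitive graphs, the two problems have been solved in situations where
SAW has positive speed, see {\sc Alm and Janson} \cite{AlJa} (two ends),
{\sc Madras and Wu} \cite{MaWu} (certain hyperbolic lattices), {\sc Nachmias and
Peres} \cite{NaPe} (non-amenable graphs of large girth), {\sc Hutchcroft}
\cite{Hut} (non-unimodular graphs), and {\sc Lehner, Lindorfer and Panagiotis}
\cite{LLP} (infinitely many ends). None of these results applies to an amenable
group of exponential growth. For such groups, previous work concerns the
connective constant, see {\sc Grimmett and Li} \cite{GrLi1}.

Throughout this paper, $S$ is arbitrary, and we assume that
\begin{equation}\label{hyp}
\begin{gathered}
\text{the commutator subgroup $[\Gamma,\Gamma]$ is not finitely generated, or}\\
\text{$\Gamma$ is metabelian and has exponential growth.}
\end{gathered}
\end{equation}
This covers $F\wr\Z^k$ for every finitely generated group $F\ne\{o\}$, the groups
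$BS(1,q)$ with $q\ge2$, the lattices in $\mathsf{Sol}$, and Thompson's group of
piecewise linear maps of the interval.

In \S\ref{bridges}, we recall the bridges of {\sc Hammersley and Welsh}
\cite{HaWe} and {\sc Kesten} \cite{Kes}. We show that under \eqref{hyp}, the
endpoint of a random bridge is spread out at an exponential rate. In
\S\ref{patterns}, this is used to join two walks at small cost and to prove a
quantitative pattern theorem.

The main work is done in \S\ref{renewal}. We show that, up to a superpolynomially
small error, the $n$-step SAW is a concatenation of independent, identically
distributed pieces of length at most $n^{\varepsilon}$. A first consequence
(Theorem \ref{main}) is that the infinite SAW exists and that
$$
c_n=a_\infty\,\mu^n\bigl(1+O(e^{-c\log^2n})\bigr).
$$
In \S\ref{clt}, we prove that the image of $W$ under any epimorphism
$\Gamma\to\Z^k$ converges, after diffusive scaling, to a non-degenerate Brownian
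motion (Theorem \ref{brown}).

In \S\ref{exponents}, we determine displacement exponents. For every generating
set, we obtain $\Ex_n\,d(o,W(n))^2\asymp n$ on lamplighter groups over $\Z$, on
$BS(1,q)$ and on lattices in $\mathsf{Sol}$ (Theorem \ref{half}), and $\nu=3/4$
on $\Z\wr\Z$ (Theorem \ref{threequarters}). The short \S\ref{DL} gives the exact
limit law of the distance on Diestel-Leader graphs.

To our knowledge, these are the first groups on which SAW is proved to be
diffusive for all generating sets, and the first amenable groups of exponential
growth for which $\nu$ is known for any generating set. It is suggested in
\cite{Hut} that $c_n=O(\mu^n)$ on every transitive graph of at least quintic
growth. Theorem \ref{main} confirms this under \eqref{hyp}, but our method does
not reach the general case. In particular, it says nothing about $\Z^k$ itself.

\section{Heights and bridges on Cayley graphs}\label{bridges}

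We identify a path from $o$ with a word $w$ over the alphabet $S$. Its length is
$|w|$, the product of its first $i$ letters is $w(i)\in\Gamma$, and its
\emph{endpoint} is $\ol w=w(|w|)$. The formal inverse $w^{-1}$ describes the
reversed path. A \emph{factor} is a subword of consecutive letters. We define
$$
\wt(w)=\mu^{-|w|},\qquad a_n=c_n\,\mu^{-n}\ge1,\qquad A_n=a_0+\dots+a_n\ge n+1 .
$$
The \emph{weight} of a set of words is the sum of their weights $\wt(w)$, and the
weight of a tuple is the product. The letters $c,C$ denote positive constants
that may change from line to line.

A \emph{height} is a non-zero homomorphism $h:\Gamma\to\R$. Given $h$, we fix
$s\in S$ with $h(s)>0$. A \emph{bridge} is a SAW $w$, possibly empty, with
$$
0<h\bigl(w(i)\bigr)\le h(\ol w)\quad\text{for}\quad 1\le i\le|w|.
$$
Concatenations of bridges are bridges. A non-empty bridge is \emph{irreducible}
if it is not a concatenation of two non-empty ones. Every bridge factorizes
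uniquely into irreducible ones. Furthermore,
\begin{equation}\label{pad}
\text{for $g\in\Gamma$ and all large $p$, there is a bridge with endpoint }s^pgs^p .
\end{equation}
Indeed, take a word $w$ with $\ol w=g$ and erase the loops of $s^pws^p$. In
particular, the endpoints of the bridges of height $\ge1$ generate $\Gamma$.

Let $I_n$ be the weight of the irreducible bridges of length $\le n$. The next
lemma goes back to \cite{HaWe} and \cite{Kes}; compare with
\cite[\S 3.1, \S 4.2]{MaSl}. We include the proof because our graphs need not
have a reflection.

\begin{lem}\label{HW}
For $n\ge1$, we have $\log A_n\le C\sqrt n$ and $0\le1-I_n\le C/\log A_n$.
\end{lem}

\begin{proof}
The number of bridges of length $n$ is supermultiplicative, hence at most
$\mu^n$. Let $k\ge1$ and $z=e^{-1/k}/\mu$. The generating functions of the
bridges and of the irreducible bridges satisfy
$1\le B(z)=1/(1-I(z))\le k+1$. In particular, $I(1/\mu)\le1$.

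Consider a SAW whose height is positive at all positive times. Cut it at the last
time of maximal height, cut the remainder at its last time of minimal height, and
so on. The parts are bridges for $h$ and $-h$ alternately, and their height
differences decrease strictly in absolute value. So the set of parts determines
the walk. If $\beta$ is a bridge for $-h$, then $s\beta^{-1}$ is one for $h$.
Hence the generating function of these half-space walks is at most
$\exp\bigl(B(z)+B(z)/z\bigr)$. If we cut an arbitrary SAW as $w'w''$ at its last
time of minimal height, then $sw'^{-1}$ and $w''$ are half-space walks. Therefore
$$
e^{-n/k}A_n\le\sum_jc_jz^j\le e^{CB(z)} .
$$
With $k=\sqrt n$ we get the first claim. With $k=n$ we get $\log A_n\le CB(z)$
and $I(z)\le I_n+e^{-1}(1-I_n)$, that is, $(1-e^{-1})(1-I_n)\le1/B(z)$.
\end{proof}

Thus $I_n\to1$, and $\wt$ is a probability measure on the irreducible bridges.
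Let $\rho$ be its image on $\Gamma$ under $w\mapsto\ol w$, and $\rho^{(r)}$ the
$r$-th convolution power.

\begin{pro}\label{spread}
Under \eqref{hyp}, there are a height $h$ and $\theta>0$ such that
$$
\rho^{(r)}(x)\le e^{-\theta r}\quad\text{for all }x\in\Gamma,\ r\ge1 .
$$
\end{pro}

\begin{proof}
We first find $h$ and bridges $u,v$ such that, for all $j$ and all bridges
$\beta_0,\dots,\beta_j$, the $2^j$ words
\begin{equation}\label{free}
\beta_0\gamma_1\beta_1\cdots\gamma_j\beta_j\,,\qquad\gamma_i\in\{uv,vu\},
\end{equation}
have distinct endpoints.

\smallskip\noindent
\underline{Case 1.} $\Gamma'=[\Gamma,\Gamma]$ is not finitely generated.
By a theorem of {\sc Bieri, Neumann and Strebel} \cite{BNS}, in the Cayley graph
formulation of \cite{Str}, the group $\Gamma'$ is finitely generated if and only
if $\{h\ge0\}$ induces a connected subgraph for every height $h$. So we can choose
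$h$ and $g$ such that $o$ and $g$ lie in different components of $\{h\ge0\}$.
Take bridges with $\ol u=s^p$ and $\ol v=s^pgs^p$. For every bridge $\beta$, the
element $s^{-p}\,\ol{u\beta}$ lies in the component of $o$, and
$s^{-p}\,\ol{v\beta}$ lies in that of $g$. Given two of the words \eqref{free}, we
apply this at the first index where they differ.

\smallskip\noindent
\underline{Case 2.} $\Gamma'$ is finitely generated and abelian, and $\Gamma$ has
exponential growth. Conjugation acts on $\Gamma'$ modulo torsion by commuting
integer matrices. If all their eigenvalues had modulus $1$, they would be roots of
unity by Kronecker's theorem, and $\Gamma$ would be virtually nilpotent. Taking a
common eigenvector of the dual action, we therefore find homomorphisms
$\chi:\Gamma\to\mathbb C^*$ and $b:\Gamma'\to\mathbb C$ with
$$
|\chi|\not\equiv1,\qquad b\not\equiv0,\qquad b(xgx^{-1})=\chi(x)\,b(g).
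$$
Let $h=\log|\chi|$. The group $\Gamma/\ker b$ is not abelian. Hence there are
bridges $u,v$ of height $\ge1$ such that $\ol{uv}=g\,\ol{vu}$ with $b(g)\ne0$.
The endpoints of the words \eqref{free} are
$\bigl(\prod_i(x_igx_i^{-1})^{\epsilon_i}\bigr)x$ with $\epsilon_i\in\{0,1\}$,
where $x$ and the $x_i$ do not depend on the $\epsilon_i$, and
$|\chi(x_{i+1})|\ge2|\chi(x_i)|$. They are distinct because the sums
$\sum_i\epsilon_i\chi(x_i)$ are.

\smallskip
In both cases, $uv$ and $vu$ have the same weight and consist of the same number
$k$ of irreducible bridges. Group $r$ independent irreducible bridges into
$\lfloor r/k\rfloor$ packets of $k$ and a remainder. Let $J$ be the number of
packets equal to $uv$ or $vu$. Given their places and all other bridges, the $2^J$
possibilities are equally likely and have distinct endpoints. Hence
$$
\rho^{(r)}(x)\le\Ex\,2^{-J}=\bigl(1-\wt(uv)\bigr)^{\lfloor r/k\rfloor}.
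$$
Since $\rho^{(r)}(x)^j\le\rho^{(rj)}(x^j)$ for all $j$, we may replace
$\lfloor r/k\rfloor$ by $r/k$.
\end{proof}

From now on, $h$ and $\theta$ are fixed.

\section{Joining two walks, and a pattern theorem}\label{patterns}

We show that every SAW has many points at which it can be connected to any other
SAW. The points are found by a last exit decomposition, as in the usual lower
bounds for capacity.

\begin{lem}\label{join}
For every large $N$ there is an integer $L\le C\log N$ with the following
property. In each SAW $w$ with $|w|<N$, one can mark at least $(|w|+1)/L$ of the
times $0,\dots,|w|$ as \emph{exposed}, in such a way that the following holds.
Let $w=uv$ and $w'=u'v'$ be two such walks, each cut at an exposed time, and let
$\beta$ be a bridge with $|\beta|\le N$. Then the pairs $(\kappa,\kappa')$ of
words of length $\le L$ for which
$$
u\gamma v'\quad\text{and}\quad u'\gamma^{-1}v\,,\qquad\text{where }
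\gamma=\kappa\beta\kappa',
$$
are both self-avoiding have total weight at least $N^{-1/4}$.
\end{lem}

\begin{proof}
Fix $M_0$ with $I_{M_0}\ge e^{-\theta/200}$. Set
$k=\lceil10\,\theta^{-1}\log N\rceil$, $\ell=kM_0$ and $L=3\ell$. Let $\xi$ be the
concatenation of $k$ independent irreducible bridges of length $\le M_0$, each with
law $\wt/I_{M_0}$. Then $|\xi|\le\ell$, and Proposition \ref{spread} gives
\begin{equation}\label{atom}
\Prb[\,\ol\xi=g\,]\le N^{-5}\quad\text{for all }g\in\Gamma .
\end{equation}
A prefix or suffix of $\xi$ consists of some of the $k$ irreducible bridges and
fewer than $M_0$ further letters. Since $I_{M_0}^{-k}\le CN^{1/20}$, unique
factorization yields, for every word $z$,
\begin{equation}\label{cost}
\Prb[\,z\text{ is a prefix or a suffix of }\xi\,]\le K\,\wt(z),
\quad\text{where }K=CN^{1/20}.
\end{equation}

Let $V$ be the vertex set of $w$. Start the path $\xi$ at a uniform random point of
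$V$. Let $y_*$ be its last point in $V$, and $\kappa$ the remaining suffix. Since
$y_*$, $\kappa$ and $\xi$ determine the starting point,
$$
\Prb[\,y_*=y,\ \kappa=z\,]\le|V|^{-1}\,\Prb[\,z\text{ is a suffix of }\xi\,].
$$
Summing over $z$ gives $\Prb[y_*=y]\le(\ell+1)/|V|$. We call $y$, and the time when
$w$ visits it, exposed if $\Prb[y_*=y]\ge1/(2|V|)$. The exposed points carry
probability $\ge1/2$, so there are at least $|V|/L$ of them. Conditioned on $y_*=y$,
where $y$ is exposed, the word $\kappa$ satisfies
\begin{equation}\label{escape}
\Prb[\kappa=z]\le2K\,\wt(z)\quad\text{and}\quad\Prb[\,\ol\kappa=g\,]\le2N^{-4}.
\end{equation}
Started at $y$, it does not return to $V$. Its height is maximal at its end, so it
remains self-avoiding when a bridge is appended.

Let $\kappa$ and $\tilde\kappa$ be these random words for the given cuts of $w$ and
$w'$, and let $\xi,\tilde\xi$ be new copies of $\xi$, all four independent. Attach
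the path $\kappa\beta\xi$ to $w$ and the path $\tilde\kappa\tilde\xi$ to $w'$, at the
respective cut points. Translate the second figure so that $\xi$ and $\tilde\xi$ end
at the same vertex. In the following list, each path includes both of its ends.
\begin{itemize}
\item[(i)] $w\cup\kappa\beta$ does not meet $w'\cup\tilde\kappa\tilde\xi$.
\item[(ii)] $\xi$ does not meet $w'\cup\tilde\kappa$.
\item[(iii)] $\beta\xi$ does not meet $w$.
\item[(iv)] $\tilde\xi$ does not meet $w'$.
\end{itemize}
Each statement concerns $O(N^2)$ pairs of vertices. A coincidence of a given pair
determines the endpoint of one of the four random words in terms of the other three
words. This is $\xi$ in (i), $\tilde\xi$ in (ii), $\kappa$ in (iii), and
$\tilde\kappa$ in (iv). By \eqref{atom} and \eqref{escape}, all four statements hold
with probability $\ge1/2$.

In that event, follow $\xi$ until it first meets $\tilde\xi$. Let $\zeta$ and
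$\tilde\zeta$ be the prefixes of $\xi$ and $\tilde\xi$ that end there, and set
$\kappa'=\zeta\,\tilde\zeta^{-1}\tilde\kappa^{-1}$. Then $w$ and the translate of
$w'$ are disjoint, and $\kappa\beta\kappa'$ is a SAW between the two cut points that
meets these walks nowhere else. So $(\kappa,\kappa')$ is as required.

By \eqref{cost} and \eqref{escape}, a given quadruple
$(\kappa,\zeta,\tilde\zeta,\tilde\kappa)$ arises with probability at most $4K^4$
times its weight. Each pair $(\kappa,\kappa')$ comes from at most $L^2$ quadruples.
The pairs obtained thus have weight at least $1/(8K^4L^2)\ge N^{-1/4}$.
\end{proof}

Exchanging the tails of two walks shows that $\log a_n$ is approximately convex.
This gives a rough a priori bound.

\begin{pro}\label{apriori}
For $n\ge2$, we have $\log A_n\le C\log^5n$.
\end{pro}

\begin{proof}
Let $n$ be large and $N=n+1$. In any two SAWs of length $n$, we can choose exposed
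times $t,t'$ with $j=|t-t'|\ge n/(3L)$. Lemma \ref{join}, with $\beta$ empty,
produces two SAWs of lengths $n\pm j+|\gamma|$, where $|\gamma|\le2L$. Together with
$t$, $t'$ and $|\gamma|$, they determine the original pair. Since
$c_{i+l}\le|S|^lc_i$, it follows that
\begin{equation}\label{convex}
2\log a_n\le\log a_{n+j}+\log a_{n-j}+C\log n
\quad\text{for some }j\in[\,cn/\log n\,,\,n\,].
\end{equation}
The function $\psi(x)=\log^5(x+e^4)$ is concave on $[0,\infty)$, and for such $j$,
$$
2\psi(n)-\psi(n+j)-\psi(n-j)\ge\frac{j^2}2\min_{[n,2n]}|\psi''|\ge c\log^2n .
$$
For $\varepsilon>0$, the sequence $\log a_n-\psi(n)-\varepsilon n$ tends to
$-\infty$. By \eqref{convex}, its maximum cannot be attained at any $n\ge n_0$, where
$n_0$ does not depend on $\varepsilon$. Hence $\log a_n\le\psi(n)+\varepsilon n+C$
for all $n$, and we let $\varepsilon\to0$.
\end{proof}

The following is a version of Kesten's pattern theorem \cite{Kes}. What matters is
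that the waiting time for a pattern is polynomial in its length and its inverse
weight.

\begin{pro}\label{pattern}
Let $R$ be a large integer and $m=R^{84}$. Let $\PP$ be a set of non-empty bridges of
length $\le R$ with $\wt(\PP)\ge1/R$. Then the SAWs of length $m$ that have no factor
in $\PP$ have weight at most $e^{-\sqrt m}$.
\end{pro}

\begin{proof}
Apply Lemma \ref{join} with $N=2m+1$, so that $L+1\le R$. Set $k=m^{2/3}$. For
$0\le i\le k$, let $\mathcal W_i$ be the set of SAWs with length in $[m,m+3Ri]$ and
at most $4R^2i$ occurrences of words of $\PP$. All these lengths are at most $2m$.

Let $i<k$. Cut $w=uv\in\mathcal W_i$ at one of its at least $m/R$ exposed times,
choose $\beta\in\PP$, and use Lemma \ref{join} with $w'=w$ and the same cut. In the
SAW $u\gamma v$, every new occurrence overlaps $\gamma$, and $|\gamma|\le3R$. So there
are at most $4R^2$ new occurrences, and $u\gamma v\in\mathcal W_{i+1}$. All choices can
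be recovered from $u\gamma v$, the occurrence $\beta$, and the lengths of $\kappa$ and
$\kappa'$. Therefore
$$
\wt(\mathcal W_i)\cdot\frac mR\cdot\frac1R\cdot N^{-1/4}
\le4R^2k\cdot R^2\cdot\wt(\mathcal W_{i+1}),
$$
whence $\wt(\mathcal W_i)\le(8/R)\,\wt(\mathcal W_{i+1})$. By Lemma \ref{HW},
$\wt(\mathcal W_0)\le e^{-k}A_{2m}\le e^{-\sqrt m}$.
\end{proof}

\section{The renewal structure}\label{renewal}

In this section, we construct the approximation by independent pieces and prove our
first main result.

\begin{thm}\label{main}
Assume \eqref{hyp}.\\
{\rm (a)} There are $a_\infty\in[1,\infty)$ and $c>0$ such that
$c_n=a_\infty\,\mu^n\bigl(1+O(e^{-c\log^2n})\bigr)$.\\
{\rm (b)} For every $j$, the law of the first $j$ steps of the uniform $n$-step SAW
converges as $n\to\infty$.
\end{thm}

We shall cut the walk in the middle of certain long bridges. A loop that passes such a
cut must contain one half of the bridge, and it then prescribes the endpoint of that
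half. This is unlikely by Proposition \ref{spread}.

\smallskip
{\bf Runs and tags.} The construction depends on a large integer $M$. Constants never
depend on $M$. Set
$$
r=\lceil\log M\cdot\log A_M\rceil\quad\text{and}\quad T=\lfloor e^{\theta r/20}\rfloor .
$$
By Proposition \ref{apriori}, $r\le M$ and
\begin{equation}\label{sizeT}
\exp(c\log^2M)\le T\le\exp(C\log^6M).
\end{equation}
A \emph{run} is a concatenation of $r$ irreducible bridges of length $\le M$. Its length
lies in $[r,M^2]$. By Lemma \ref{HW}, the runs have total weight $I_M^{\,r}\ge M^{-C}$.

Since $\Gamma$ is not cyclic, there is $s'\in S\setminus\{s\}$ with $h(s')\ge0$. Then
$ss'$ is a bridge. With $k=\lceil\log_2(2M^2)\rceil$, consider the $2^k$ bridges
$$
\tau=s^{3k+3}\,v_1\cdots v_k\,ss',\qquad v_i\in\{sss',\,ss's\}.
$$
Two distinct occurrences of such a word $\tau$ cannot overlap. Indeed, let $p>|\tau|/2$
be the length of its initial block of letters $s$. A proper suffix that is also a prefix
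ends with $s'$, so it is longer than $p$. Its first $p$ letters then include letter number
$p+1$ of $\tau$, which is $s'$, a contradiction.

A run contains at most $M^2$ of these $2^k$ words. We can therefore fix one of them, the
\emph{tag} $\tau$, such that the set $\Xi$ of runs not containing $\tau$ carries at least
half the weight of all runs. By Proposition \ref{spread},
\begin{equation}\label{runatom}
\wt\bigl(\{\xi\in\Xi:\ol\xi=x\}\bigr)\le e^{-\theta r}\le T^{-20}
\quad\text{for all }x\in\Gamma .
\end{equation}
The set $\PP=\{\tau\xi\tau\xi'\tau:\xi,\xi'\in\Xi\}$ has weight $\ge M^{-C}$. So it
satisfies the hypotheses of Proposition \ref{pattern}, with $R$ a fixed power of $M$. We
write
$$
m=R^{84}=M^D,
$$
where the integer $D$ does not depend on $M$. By \eqref{sizeT}, for large $M$ the number
$T$ exceeds any fixed power of $m$, and $e^{\sqrt m}$ exceeds any fixed power of $T$.

\smallskip
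{\bf Chains.} Since tags cannot overlap, every word has a unique representation
$u_0\tau u_1\cdots\tau u_j$ in which the \emph{gaps} $u_i$ do not contain $\tau$. A tag is
a \emph{cut} if both adjacent gaps belong to $\Xi$. A word without cuts has no factor in
$\PP$.

A SAW of length $\le m$ without cuts is called a \emph{head} if its last gap is in $\Xi$, a
\emph{tail} if its first gap is in $\Xi$, and a \emph{piece} if it is both. A \emph{chain}
is a word
\begin{equation}\label{chain}
\alpha\,\tau\,\sigma_1\tau\cdots\sigma_k\tau\,\omega\qquad(k\ge0),
\end{equation}
where $\alpha$ is a head, the $\sigma_i$ are pieces, and $\omega$ is a tail. It need not be
self-avoiding. Its cuts are exactly the displayed tags, so the representation \eqref{chain}
is unique. Let $f_n$ be the weight of the chains of length $n$.

Set $\wt_\lambda(w)=(\lambda\mu)^{-|w|}$, where $\lambda>0$ is determined by
$\sum_\sigma\wt_\lambda(\sigma\tau)=1$, the sum ranging over all pieces. Let
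$\alpha,\sigma_1,\sigma_2,\dots$ be independent. Here, $\alpha$ is a head chosen with
probability proportional to $\wt_\lambda$, and
$\Prb[\sigma_j=\sigma]=\wt_\lambda(\sigma\tau)$. We define the infinite random word
$$
Y=\alpha\,\tau\,\sigma_1\tau\,\sigma_2\tau\cdots,\qquad\text{and}\qquad
X_j=|\sigma_j\tau|\le2m .
$$
Let $U_j$ be the probability that $X_1+\dots+X_k=j$ for some $k\ge0$. Then
\begin{equation}\label{fn}
f_n=\lambda^n\sum_{\alpha,\omega}\wt_\lambda(\alpha\tau\omega)\,U_{n-|\alpha\tau\omega|}\,.
\end{equation}

We say that $M$ is \emph{good} if $A_m\le T^{1/3}$. At the end, it will turn out that all
large $M$ are good.

\begin{lem}\label{compare}
Let $M$ be large and good. Then $|\log\lambda|\le T^{-3/2}$. For $m<n\le T$, the symmetric
difference of the sets of SAWs and of chains of length $n$ has weight $O(T^{-10})$. Moreover,
$A_T\le T^2$.
\end{lem}

\begin{proof}
Let $m<n\le T^2$. Split a SAW of length $n$ at its cuts. If it is not a chain, then one of
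the parts is longer than $m$. So the walk has a factor of length $m$ which itself has no
factor in $\PP$. By Propositions \ref{pattern} and \ref{apriori} and by \eqref{sizeT},
\begin{equation}\label{nonchain}
\wt\{\text{SAWs of length $n$ that are not chains}\}\le A_n^2\,e^{-\sqrt m}\le T^{-10}.
\end{equation}
In particular, $f_n\ge1/2$. If $\lambda<1$, then \eqref{fn} gives
$f_n\le A_m^2\,\lambda^{n-3m}$. Taking $n=T^2$, we find $\log\lambda\ge-T^{-3/2}$.
Consequently, $\wt_\lambda\le2\,\wt$ on words of length $\le T$.

Next, consider a chain of length $n$ that has a \emph{loop}, that is, a non-empty factor with
endpoint $o$. The head, the pieces and the tail are self-avoiding, so the loop contains a
letter of some cut. This cut and its two adjacent gaps form a bridge, which cannot contain
the loop. Hence the loop contains one of these gaps entirely. That gap $\xi\in\Xi$ is the
first or the last gap of one of the constituents $\alpha,\sigma_1,\dots,\sigma_k,\omega$.

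Fix $k$, the index of that constituent, whether $\xi$ is its first or last gap, and the numbers
of letters of the loop before and after $\xi$. There are $O(n^4)$ possibilities. If we also fix
the other constituents and the rest of the distinguished one, then $\ol\xi$ is determined. By
\eqref{runatom}, the sum of $\wt_\lambda(\xi)$ is then at most $2T^{-20}$. We now sum over the
remaining data, ignoring the total length. Every other $\sigma_i\tau$ contributes the factor
$1$. The head, the tail and the rest of the distinguished constituent contribute at most $2A_m$
each, and the at most two remaining tags contribute at most $2$ each. Thus
\begin{equation}\label{nonsaw}
\wt_\lambda\{\text{chains of length $n$ that are not SAWs}\}
\le Cn^4A_m^3\,T^{-20}\le T^{-10}.
\end{equation}

Since every piece is both a head and a tail,
$$
\tfrac12\le\wt_\lambda(\tau)^{-1}\le\sum_{\alpha,\omega}\wt_\lambda(\alpha\tau\omega)\le2A_m^2 .
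$$
Any $2m$ consecutive terms of $(U_j)_{j\ge0}$ have sum $\ge1$. By \eqref{fn}, there is
$n\in(T^2-2m,T^2]$ with $\lambda^{-n}f_n\ge1/(4m)$, and then $\lambda^{-n}a_n\ge1/(5m)$ by
\eqref{nonsaw}. Proposition \ref{apriori} now gives $\log\lambda\le T^{-3/2}$.

So $\lambda^n=1+O(T^{-1/2})$ for $n\le T$, and the second claim follows from \eqref{nonchain}
and \eqref{nonsaw}. Finally, $a_n\le f_n+1\le CA_m^2\le CT^{2/3}$ for $m<n\le T$, whence
$A_T\le T^2$.
\end{proof}

The next lemma will provide aperiodicity and non-degeneracy.

\begin{lem}\label{mixture}
Let $\upsilon_0,\upsilon_1$ be two fixed distinct bridges, and let $M$ be large and good. Then
the random piece $\sigma_1$ can be sampled as follows. With probability $1/m$, it is declared
\emph{special}. In that case, it equals $\xi\,\tau\,\upsilon_\epsilon\,\tau\,\xi'$, where
$\epsilon\in\{0,1\}$ is a fair coin independent of $(\xi,\xi')\in\Xi^2$.
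\end{lem}

\begin{proof}
For large $M$, both $\upsilon_\epsilon$ are shorter than $\tau$ and than every run. So
$\xi\tau\upsilon_\epsilon\tau\xi'$ is a bridge without cuts of length $\le R$, and hence a piece.
By Lemma \ref{compare}, its probability is at least $c\,\wt(\tau\xi\tau\xi'\tau)$. Now use
$c\,\wt(\PP)\ge c/R\ge1/m$.
\end{proof}

In particular, let $Z$ be an integer-valued function of $\sigma_1$ that increases by $1$ when
$\upsilon_0$ is replaced by $\upsilon_1$. Then
\begin{equation}\label{charf}
|\Ex\,e^{itZ}|\le1-\tfrac1m\bigl(1-\cos\tfrac t2\bigr)\le1-c\,t^2/m
\quad\text{for }|t|\le\pi .
\end{equation}

\begin{lem}\label{renew}
If $M$ is large and good, and $j\ge m^6$, then $U_j=\bigl(1+O(T^{-10})\bigr)/\Ex X_1$.
\end{lem}

\begin{proof}
The polynomial
$$
Q(z)=\sum_{j<2m}\Prb[X_1>j]\,z^j=\frac{1-\Ex\,z^{X_1}}{1-z}
$$
has no zeros in $|z|<1$, and $1/Q(z)=\sum_j(U_j-U_{j-1})z^j$. For $|t|\le1/(2m)$, we have
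$\operatorname{Re}Q(e^{it})\ge1$. For $1/(2m)\le|t|\le\pi$, we apply \eqref{charf} to $Z=X_1$,
with $\upsilon_0$ empty and $\upsilon_1=s$, and get $|Q(e^{it})|\ge c/m^2$. Since $|Q'|\le Cm^2$
in $|z|\le1+1/m$, it follows that $|Q|\ge c/m^2$ for $1\le|z|\le1+m^{-5}$. Cauchy's estimate gives
$$
|U_j-U_{j-1}|\le Cm^2(1+m^{-5})^{-j}.
$$
Hence $|U_j-1/Q(1)|\le Cm^7e^{-m/2}$ for $j\ge m^6$, and $Q(1)=\Ex X_1\le2m$.
\end{proof}

\begin{pro}\label{coupling}
Let $M$ be large and good, and $2m^6\le n\le T$. Then
$a_n=a_T\bigl(1+O(T^{-1/2})\bigr)$. The uniform $n$-step SAW $W$ can be coupled with $Y$ so that
their first $n-2m^6$ letters agree with probability $1-O(T^{-10})$.
\end{pro}

\begin{proof}
By \eqref{fn} and Lemma \ref{renew},
$$
\lambda^{-n}f_n=\frac{1+O(T^{-10})}{\Ex X_1}\,
\sum_\alpha\wt_\lambda(\alpha\tau)\sum_\omega\wt_\lambda(\omega).
$$
Together with Lemma \ref{compare} and $a_n\ge1$, this proves the first claim.

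For the second, Lemma \ref{compare} allows us to replace $W$ by a uniform chain of length $n$.
Consider its shortest prefix $w=\alpha\tau\sigma_1\tau\cdots\sigma_k\tau$ with $|w|\ge n-2m^6$.
Then $n-|w|\ge2m^6-2m$. By Lemma \ref{renew}, the probability of a given $w$ is
$$
\frac{\wt_\lambda(w)}{\lambda^{-n}f_n}\sum_\omega\wt_\lambda(\omega)\,U_{n-|w|-|\omega|}
=\frac{\wt_\lambda(w)}{\sum_\alpha\wt_\lambda(\alpha\tau)}\bigl(1+O(T^{-10})\bigr).
$$
The last fraction is the probability that $w$ is the corresponding prefix of $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
There are arbitrarily large good $M$. Otherwise we would have
$$
\log A_{M^D}\ge c\log M\cdot\log A_M\ge2D^5\log A_M
$$
for all large $M$, and iterating this contradicts Proposition \ref{apriori}.

Let $M$ be large and good, and let $m',T'$ be the parameters belonging to
$M'=\lfloor T^{1/(7D)}\rfloor$. Then $2m'^6\le T$. By \eqref{sizeT}, $M'>M$ and $T'\ge T^6$.
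Lemma \ref{compare} gives $A_{m'}\le A_T\le T^2\le T'^{1/3}$, so $M'$ is good too. Moreover,
$[T,T']\subset[2m'^6,T']$. Repeating this step, we get a sequence $(T_i)$ with
$T_{i+1}\ge T_i^6$ such that
$$
a_n=a_{T_i}\bigl(1+O(T_{i+1}^{-1/2})\bigr)\quad\text{for }T_i\le n\le T_{i+1}.
$$
Thus $(a_n)$ is bounded. In particular $A_m=O(m)$, and \emph{all large $M$ are good.}

Given a large $n$, we now take $M=\lfloor n^{1/(7D)}\rfloor$. Then $2m^6\le n/2$ and
$T\ge e^{c\log^2n}\ge n^2$. Let $n\le n'\le n^2$. By Proposition \ref{coupling},
$a_{n'}/a_n=1+O(e^{-c\log^2n})$. Also, the first $\lfloor n/2\rfloor$ steps of the uniform SAWs of
lengths $n$ and $n'$ have laws at total variation distance $O(e^{-c\log^2n})$. Summing these errors
along $n,n^2,n^4,\dots$ proves (a) and (b).
\end{proof}

\section{The invariance principle}\label{clt}

We now know that Proposition \ref{coupling} holds for all large $M$. In that coupling, for
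$2m^6\le n\le T$,
\begin{equation}\label{close}
\Bigl\|\max_{i\le n}d\bigl(W(i),Y(i)\bigr)\Bigr\|_{L^2}\le Cm^6 .
\end{equation}
The law of the pieces changes with $M$. We shall compare their variances for different $M$ through
the walk $W$, which does not depend on $M$.

\begin{thm}\label{brown}
Assume \eqref{hyp}, and let $\varphi:\Gamma\to\R^k$ be a homomorphism whose image spans $\R^k$. As
$n\to\infty$, the process
$$
\Bigl(n^{-1/2}\,\varphi\bigl(W(\lfloor nt\rfloor)\bigr)\Bigr)_{0\le t\le1}
$$
converges in law to a centred Brownian motion with positive definite covariance matrix. The
covariance matrix of $n^{-1/2}\varphi(W(n))$ converges to that matrix, and
$\Ex_n\max_{i\le n}|\varphi(W(i))|^2\le Cn$.
\end{thm}

\begin{proof}
First let $\varphi$ be real-valued. Put $g_j=\ol{\sigma_j\tau}$ and
$$
\delta=\frac{\Ex\,\varphi(g_1)}{\Ex X_1}\,,\qquad V_j=\varphi(g_j)-\delta X_j\,,\qquad
\Delta_M^2=\frac{\Ex V_1^2}{\Ex X_1}\,.
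$$
Then $|\delta|\le C$, and the $V_j$ are i.i.d., centred and bounded by $Cm$. Let $K(i)$ be the
smallest $j\ge0$ with $|\alpha\tau|+X_1+\dots+X_j\ge i$. This is a stopping time, $K(i)\le i$, and
\begin{equation}\label{decomp}
\varphi\bigl(Y(i)\bigr)=\delta\,i+V_1+\dots+V_{K(i)}+O(m).
\end{equation}
By Wald's identities, $V_1+\dots+V_{K(i)}$ has mean $0$ and variance
$\Delta_M^2\bigl(i+O(m)\bigr)$.

\smallskip
{\it The drift.} The map $w\mapsto w^{-1}$ permutes the SAWs of length $n$, so
$\Ex_n\,\varphi(W(n))=0$. With $n=T$ in \eqref{close} and \eqref{decomp}, we get
\begin{equation}\label{drift}
|\delta|\le Cm^6/T .
\end{equation}

\smallskip
{\it The variance.} Let $\Delta(n)=n^{-1/2}\|\varphi(W(n))\|_{L^2}$. By the above,
\begin{equation}\label{var}
\Delta(n)=\Delta_M+O(m^6/\sqrt n\,)\quad\text{for }2m^6\le n\le T .
\end{equation}
Choosing $M=\lfloor n^{1/(24D)}\rfloor$, we find $|\Delta(n')-\Delta(n)|\le Cn^{-1/4}$ for
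$n\le n'\le n^2$. Hence $\Delta(n)=\Delta+O(n^{-1/4})$ for some $\Delta\ge0$. Now \eqref{var} with
$n=m^{24}$ gives
$$
\Delta_M=\Delta+O(m^{-6}).
$$
Apply Lemma \ref{mixture} with $\upsilon_0$ empty and $\varphi(\ol{\upsilon_1})\ne0$, which is
possible by \eqref{pad}. The coin changes $V_1$ by $\varphi(\ol{\upsilon_1})-\delta|\upsilon_1|$, and
this is bounded away from $0$ by \eqref{drift}. Hence $\Ex V_1^2\ge c/m$ and $\Delta_M\ge c/m$. For
large $M$, this exceeds the error $O(m^{-6})$, so $\Delta>0$.

\smallskip
{\it The process.} Take again $M=\lfloor n^{1/(24D)}\rfloor$. By \eqref{close}, \eqref{decomp} and
\eqref{drift},
$$
\Bigl\|\max_{i\le n}\bigl|\varphi(W(i))-V_1-\dots-V_{K(i)}\bigr|\Bigr\|_{L^2}\le Cn^{1/4}.
$$
Doob's inequality gives the bound on the maximum. Set $k_n=n/\Ex X_1$. We have $|V_j|=o(\sqrt n\,)$
uniformly and $k_n\,\Ex V_1^2/n\to\Delta^2$. By the invariance principle for triangular arrays
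\cite{Pro}, the process $n^{-1/2}\sum_{j\le k_nt}V_j$ converges on compact time intervals to Brownian
motion with variance $\Delta^2t$. By Kolmogorov's inequality,
$\max_{j\le n}|X_1+\dots+X_j-j\,\Ex X_1|=O(m\sqrt n\,)$ in probability. Therefore
$K(\lfloor nt\rfloor)/k_n\to t$ in probability, uniformly for $t\in[0,1]$, and the convergence of the
process follows.

For $\R^k$-valued $\varphi$, the first two steps apply to every non-zero linear functional of
$\varphi$. By polarization, the covariance matrices converge, and the limit is positive definite. The
third step is unchanged.
\end{proof}

\section{Displacement exponents}\label{exponents}

We first consider three families of groups in which the range of the projection to $\Z$ controls the
distance.

\begin{thm}\label{half}
Let $\Gamma$ be $F\wr\Z$ with $F$ finite and non-trivial, or $BS(1,q)=\Z[1/q]\rtimes\Z$ with $q\ge2$,
or $\Z^2\rtimes\Z$, where $\Z$ acts by a hyperbolic matrix in $SL_2(\Z)$. For every finite symmetric
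generating set and $n\ge1$,
$$
c\,n\le\Bigl(\Ex_n\,d\bigl(o,W(n)\bigr)\Bigr)^2\le\Ex_n\,d\bigl(o,W(n)\bigr)^2\le C\,n .
$$
\end{thm}

\begin{proof}
All these groups satisfy \eqref{hyp}. Let $\varphi$ be the projection onto $\Z$. If $|w|=n$ and
$H=1+\max_i|\varphi(w(i))|$, then
$$
c\,|\varphi(\ol w)|\le d(o,\ol w)\le C(H+\log n).
$$
The upper bound is standard. In $F\wr\Z$, all lamps lit by $w$ lie within distance $CH$ of $0$. In
$BS(1,q)$, the $\Z[1/q]$-coordinate of $\ol w$ has denominator $q^{O(H)}$ and size at most
$n\,q^{O(H)}$, and one uses its expansion in base $q$. In the third case, the $\Z^2$-coordinate has
norm at most $n\,e^{CH}$, and each $v\in\Z^2$ has word length $O(\log(2+\|v\|))$ in $\Gamma$. Now apply
Theorem \ref{brown}.
\end{proof}

On $\Z\wr\Z$, the distance is dominated by the states of the lamps. Simple random walk has exponent
$3/4$ there, see {\sc Revelle} \cite{Rev}, because it visits about $n^{1/2}$ lamps and leaves each in a
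state of size about $n^{1/4}$. The independent pieces allow us to carry this picture over to SAW.

\begin{thm}\label{threequarters}
On every Cayley graph of $\Z\wr\Z$, we have $\Ex_n\,d\bigl(o,W(n)\bigr)=n^{3/4+o(1)}$.
\end{thm}

\begin{proof}
The elements are pairs $x=(\eta,k)$, where $k=\varphi(x)\in\Z$ and $\eta:\Z\to\Z$ has finite support.
The product is $(\eta,k)(\eta',k')=(\eta+\eta'(\cdot-k),k+k')$. If the interval $J\subset\Z$ contains
$0$, $k$ and the support of $\eta$, then
$$
c\,\|\eta\|_1\le d(o,x)\le C\bigl(\|\eta\|_1+|J|\bigr).
$$
Fix $0<\varepsilon\le1/24$ and take $M=\lfloor n^{\varepsilon/D}\rfloor$. Then $m\le n^\varepsilon$, and
$T\ge n^2$ for large $n$. With the notation of \S\ref{clt}, let
$$
K=K(n),\qquad Z_j=\varphi(g_j),\qquad H_j=Z_1+\dots+Z_j\,,\qquad g_1\cdots g_K=(\eta,H_K).
$$
By \eqref{close}, we may replace $d(o,W(n))$ by $d(o,g_1\cdots g_K)$, with mean error $O(m^6)$. By
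\eqref{close} and Theorem \ref{brown}, we can choose $J$ for this element with $\Ex|J|^2\le Cn$. It
therefore suffices to show
\begin{equation}\label{lamps}
c\,m^{-3}\,n^{3/4}\le\Ex\|\eta\|_1\le C\,m^4\,n^{3/4}.
\end{equation}
Let $\Phi(t)=\Ex\,e^{itZ_1}$. By \eqref{pad}, there are two bridges whose endpoints have
$\varphi$-values differing by $1$. So \eqref{charf} gives $|\Phi(t)|\le1-ct^2/m$ for $|t|\le\pi$.

\smallskip
{\it Upper bound.} Let $G_j(t)$ be the Fourier transform of the lamp configuration of $g_j$. Then
$$
\widehat\eta(t)=\sum_y\eta(y)\,e^{ity}=\sum_{j\le K}e^{itH_{j-1}}G_j(t).
$$
We have $|G_j|\le Cm$ and $|G_j(t)-G_j(0)|\le Cm^2|t|$. The sum of all lamps is a homomorphism, so
\eqref{drift} gives $|\Ex\,G_1(0)|\le Cm^7/T$. Let $1/n\le|t|\le\pi$. Then
$b=\Ex\,G_1(t)/(1-\Phi(t))$ satisfies $|b|\le Cm^3/|t|$. The random variables
$G_j^*=G_j(t)+b\,(e^{itZ_j}-1)$ are centred and bounded by $Cm^4$, and
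$$
\widehat\eta(t)=\sum_{j\le K}e^{itH_{j-1}}G_j^*-b\,(e^{itH_K}-1).
$$
The sum is a martingale stopped at $K\le n$, and the last term is $O(m^3|H_K|)$. Hence
$\Ex|\widehat\eta(t)|^2\le Cm^8n$. For $|t|\le1/n$, we use $|\widehat\eta(t)|\le Cn$. By Parseval's
identity, $\Ex\|\eta\|_2^2\le Cm^8n$. Since $\|\eta\|_1\le|J|^{1/2}\|\eta\|_2$, the Cauchy-Schwarz
inequality gives the upper bound in \eqref{lamps}.

\smallskip
{\it Lower bound.} Take bridges $u,v$ whose endpoints do not commute, and apply Lemma \ref{mixture} with
$\upsilon_0=uv$ and $\upsilon_1=vu$. These words have the same length and the same $\varphi$-value. Their
lamp configurations differ at some site $y_0$. Let $k=\lfloor n/(4m)\rfloor$, so that $k\le K$. Let
$\ell(y)$ be the number of special pieces among $\sigma_1,\dots,\sigma_k$ for which, in the word
$\sigma_1\tau\sigma_2\tau\cdots$, the factor $\upsilon_\epsilon$ begins with the lamplighter at $y$.

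The coins affect neither $K$ nor $\ell$. Given everything else, $\eta(y+y_0)$ is an affine function of the
coins with integer coefficients, at least $\ell(y)$ of which are non-zero. By Khintchine's inequality,
$\Ex\|\eta\|_1\ge c\,\Ex\sum_y\ell(y)^{1/2}$. Now
$$
\Ex\sum_y\ell(y)=k/m\ge c\,n/m^2 .
$$
Furthermore, $\max_y\Prb[H_j=y]\le\int_{-\pi}^\pi|\Phi(t)|^j\,dt\le C\sqrt{m/j}$ for $j\ge1$, so that
$$
\Ex\sum_y\ell(y)^2\le\sum_{i,j\le k}\Prb\bigl[\,|H_i-H_j|\le Cm\,\bigr]\le C(mk)^{3/2}\le Cn^{3/2}.
$$
H\"older's inequality
$\Ex\sum\ell\le\bigl(\Ex\sum\ell^{1/2}\bigr)^{2/3}\bigl(\Ex\sum\ell^2\bigr)^{1/3}$
yields the lower bound in \eqref{lamps}.
\end{proof}

\section{A remark on Diestel-Leader graphs}\label{DL}

For one natural generating set of $\Z_q\wr\Z$, we can identify the limit law of the distance. Place the
lamps on the edges of $\Z$, and let a step consist in crossing an edge and setting its lamp to an arbitrary
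state. The Cayley graph is the Diestel-Leader graph $\mathsf{DL}(q,q)$, see {\sc Woess} \cite{Woe}. Let
$h(x)$ be the position of the lamplighter. The \emph{span} $\mathfrak s(x)$ is the length of the smallest
interval that contains $0$, $h(x)$ and all edges whose lamp is lit. Then
$$
d(o,x)=2\,\mathfrak s(x)-|h(x)|,
$$
see {\sc Bertacchi} \cite{Ber} and, for the span, {\sc Brofferio and Woess} \cite[\S4]{BrWo}.

\begin{cor}
On $\mathsf{DL}(q,q)$, $q\ge2$, there is $\Delta>0$ such that
$$
\frac{d\bigl(o,W(n)\bigr)}{\Delta\sqrt n}\longrightarrow
2\Bigl(\max_{t\le1}B_t-\min_{t\le1}B_t\Bigr)-|B_1|\quad\text{in law,}
$$
where $(B_t)$ is standard Brownian motion.
\end{cor}

\begin{proof}
Within $\{h\ge0\}$, the lamps to the left of $0$ cannot be changed. So this half-space is disconnected, and
$h$ can serve as the height in Proposition \ref{spread}. Take $M=\lfloor n^{1/(24D)}\rfloor$. By Proposition
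\ref{pattern}, outside a set of weight $A_n^2e^{-\sqrt m}=o(1)$, every factor of $W$ of length $m$ contains a
word of $\Xi$.

Suppose that $W=u\xi v$ with $\xi\in\Xi$, and that at time $n$ all lamps are off on the edges crossed by
$\xi$. Then $u$, $v$ and $h(\ol\xi)\in\{1,\dots,M^2\}$ determine $\ol\xi$. By \eqref{runatom}, these walks have
weight at most $A_n^2M^2T^{-20}=o(1)$.

As $a_n\ge1$, with probability tending to $1$ there are lit lamps at time $n$ within distance $m$ of both
$\max_ih(W(i))$ and $\min_ih(W(i))$. In that case, $\mathfrak s(W(n))$ differs from the difference of these two
numbers by at most $2m=o(\sqrt n\,)$. Theorem \ref{brown} completes the proof.
\end{proof}

By contrast, the graphs $\mathsf{DL}(q,r)$ with $q\ne r$ are non-unimodular, and SAW on them has positive speed
by \cite{Hut}.

\end{document}
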